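\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,bm,enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Open Problem}

\newcommand{\calG}{\mathcal{G}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator*{\E}{\mathbb{E}}
\DeclareMathOperator{\dist}{dist}
\newcommand{\BC}{\mathsf{BClique}}
\newcommand{\BCb}{\mathsf{BClique}_{\mathrm{block}}}
\newcommand{\NE}{\mathrm{NonEdge}}
\newcommand{\GT}{\textsc{Greater Than}}

\title{Tight Average-Case Bounds for Binary-Encoded Clique\\
in Cutting Planes and Communication Complexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

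\begin{document}
\maketitle

\begin{abstract}
We determine the length of cutting planes refutations of binary-encoded clique
formulas on random graphs, up to a constant factor in the exponent. For every
clique size $k\le N^{1/250}$ and every edge probability $1/N\le p<1$, with high
probability the formula is either satisfiable or its shortest refutation has
length $N^{\Theta(\log N/\log(1/p))}$. This is $N^{\Theta(k)}$ near the
threshold for containing a $k$-clique, and $N^{\Theta(\log N)}$ for $p=1/2$.
The previous bound for dag-like cutting planes required $p$ to tend to $1$.
We also determine the cost of finding a falsified clause by a deterministic
protocol with a \GT{} oracle.
\end{abstract}

\tableofcontents

\section{Introduction}

Deciding whether an $N$-vertex graph has a clique of size $k$ is one of Karp's
original $\mathbf{NP}$-complete problems~\cite{Karp}. Exhaustive search takes
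time $N^{O(k)}$, and the Exponential Time Hypothesis rules out time
$N^{o(k)}$~\cite{CHKX}. The problem is believed to remain this hard on
Erd\H{o}s--R\'enyi graphs whose density is near the threshold at which
$k$-cliques appear. Unconditional results in this direction are available only
for restricted models, such as bounded-depth and monotone
circuits~\cite{Ros08,Ros14}.

\subsection{Clique in Proof Complexity}

In proof complexity one writes a CNF formula claiming that a given graph has a
$k$-clique, and asks for the length of its shortest refutation. We study
\emph{cutting planes}~\cite{CCT}, which reasons with linear inequalities and
models the methods of the same name in integer programming. A clique member can
be described in \emph{unary}, with one variable per vertex, or in
\emph{binary}, with $\log N$ variables.

For the unary encoding, average-case lower bounds of the form $N^{\Omega(k)}$
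are known for tree-like resolution~\cite{BGL}, regular
resolution~\cite{ABRLNR}, and Sherali--Adams with bounded
coefficients~\cite{RPR}. Atserias~\cite{Ats} recently obtained such a bound for
general resolution on worst-case graphs. De Rezende, Engstr\"om, Ghannane and
Risse~\cite{REGR} proved an $N^{\Omega(\log N)}$ bound for \emph{tree-like}
cutting planes at density $1/2$, as part of a result on tree-like semantic
systems that covers several encodings.

For the binary encoding, Lauria, Pudl\'ak, R\"odl and Thapen~\cite{LPRT} proved
an optimal $N^{\Omega(\log N)}$ resolution bound at density $1/2$; see
also~\cite{DGGM}. The work closest to ours is that of de Rezende, Engstr\"om,
Ghannane, Janett and Riazanov~\cite{REGJR}, who gave the first bound for general
(dag-like) cutting planes. For a random graph with $k$ blocks of $n$ vertices
and edge probability $p$, they proved the length lower bound
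\begin{equation}\label{eq:old}
 \exp\Bigl(\Omega\Bigl(\min\Bigl(\frac1{\sqrt{1-p}},\
 \frac{n^{1/4}}{\log(kn)}\Bigr)\Bigr)\Bigr).
\end{equation}
This is exponential for very dense graphs, but it is superpolynomial only when
$1-p=o(1/\log^2n)$. To our knowledge it has not been improved since.

\subsection{Our Contributions}

Our main result gives the correct exponent, from sparse graphs to graphs of
density $1-N^{-\Omega(1)}$. The lower bound holds even for semantic cutting
planes, and the upper bound is attained by exhaustive search.

\begin{theorem}\label{thm:main}
Let $N$ be a power of $2$, let $2\le k\le N^{1/250}$, and let $1/N\le p<1$.
Asymptotically almost surely, either $\bm G\sim\calG(N,p)$ contains a
$k$-clique, or the shortest cutting planes refutation of its binary-encoded
$k$-clique formula has length
\[
 N^{\Theta(\log N/\log(1/p))}.
\]
\end{theorem}

The table compares the two results. In each row $k\le N^{1/250}$, and the
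formula is unsatisfiable asymptotically almost surely.
\begin{center}
\renewcommand{\arraystretch}{1.35}
\begin{tabular}{llll}
edge probability & clique size & bound \eqref{eq:old} & Theorem~\ref{thm:main}\\
\hline
$N^{-4/(k-1)}$ & $k\ge5$ & $2^{\Omega(\sqrt{k/\log N})}$ & $2^{\Theta(k\log N)}$\\
$1/2$ & $k\ge2\log N$ & trivial & $2^{\Theta(\log^2N)}$\\
$1-N^{-\gamma}$, $0<\gamma<1/250$ & $k=\lfloor N^{1/250}\rfloor$
 & $2^{\Omega(N^{\gamma/2})}$ & $2^{\Theta(N^\gamma\log^2N)}$
\end{tabular}
\end{center}

We next turn to two questions from~\cite{REGJR}. The first asks whether the
\emph{Ramsey principles} of~\cite{LPRT} are hard for cutting planes. A
refutation of such a formula certifies that a graph has no clique and no
independent set of size $c\log N$. We show hardness for almost all graphs.

\begin{corollary}\label{cor:ramsey}
For every constant $c>2$, the shortest cutting planes refutation of the Ramsey
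principle for $\bm G\sim\calG(N,1/2)$ asymptotically almost surely has length
$N^{\Theta(\log N)}$.
\end{corollary}

The second asks whether, at constant density, two players can find a falsified
clause with a deterministic protocol of logarithmic cost that uses a \GT{}
oracle. For the binary encoding and the variable partition of~\cite{REGJR}, the
answer is no.

\begin{theorem}[Informal]\label{thm:gt-informal}
For random graphs with the parameters of Theorem~\ref{thm:main}, finding a
falsified clause deterministically with a \GT{} oracle has cost
$\Theta(\log^2N/\log(1/p))$. At constant density this is $\Theta(\log^2N)$.
\end{theorem}

\subsection{Discussion}

The bound \eqref{eq:old} holds for every $k$, whereas ours needs $k$ to be at
most a small power of the number of vertices. Within that range we improve
\eqref{eq:old} at every density, and beyond it we make no claim. We have not
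optimized the constants, but our proof does need the naming of a block to be
much cheaper than the naming of a vertex.

\begin{problem}
Does the lower bound of Theorem~\ref{thm:main} hold for $k=\sqrt N$?
\end{problem}

The resolution bound of~\cite{LPRT} holds for \emph{every} Ramsey graph, while
our argument uses a stronger form of pseudorandomness.

\begin{problem}
Extend Corollary~\ref{cor:ramsey} to all Ramsey graphs.
\end{problem}

Our lower bound also holds when a vertex is described by two digits, each
written in unary (Section~\ref{sec:cp}). It does not cover the unary encoding
itself. Finally, lower bounds for unrestricted resolution over parities have
recently been found for other formulas~\cite{Braun,Pang}, so the following
question is timely.

\begin{problem}
Prove Theorem~\ref{thm:main} for resolution over parities.
\end{problem}

\subsection{Techniques}

As in~\cite{REGJR}, we give half of the bits of each clique member to Alice and
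half to Bob, and view a refutation as a triangle-DAG. The bottleneck counting
argument used there, which builds on~\cite{HC,Sok24,BW}, needs $q$ random
vertices to form a clique with constant probability. This limits it to
$q\approx(1-p)^{-1/2}$. We work with $q\approx\log n/\log(1/p)$, where that
probability is $n^{-\Theta(q)}$.

\paragraph{Cutting planes.}
Our outline is that of the dag-like lifting theorem of Garg, G\"o\"os, Kamath
and Sokolov~\cite{GGKS}. We discard a few rows and columns for each node, and
then follow a structured rectangle from the root to a leaf. Structured means
fixed on a few blocks and spread on the others, as in~\cite{GLMWZ,GPW}.
In~\cite{GGKS} Bob's input is much longer than Alice's, and only her side has to
be spread. Here both sides have to be spread. Fixing blocks to repair one side
can damage the other, and this may continue for many rounds.

Our main new tool is a \emph{closure game} that bounds this process. For any
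triangle, all but an $n^{-\Omega(q)}$ fraction of the rows have a strategy that
repairs Alice's side by adding at most $q$ blocks in total, whichever $q$ blocks
Bob adds along the way. The same holds for columns. Playing a row against a
column gives a cheap protocol that finds a structured rectangle inside the
triangle. The DAG lower bound is thus reduced to a statement about protocols.

\paragraph{Communication.}
That statement says that a cheap protocol cannot always output a set of blocks
containing a non-edge. We prove it by an adversary argument adapted from
Chattopadhyay, Filmus, Koroth, Meir and Pitassi~\cite{CFKMP}, from whom we take
the idea of discarding inputs that would make the other side empty or no longer
spread. Their gadgets act on each block separately, whereas being a clique
couples all blocks. We therefore expand the clique indicator into centered
terms, in the spirit of~\cite{RPR}. We show that these terms are weakly
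correlated even when the previously chosen vertices depend arbitrarily on one
player's input.

\section{Preliminaries}

Logarithms are binary, $[k]=\{1,\dots,k\}$, and $\bm x\sim A$ denotes a uniform
sample from the set $A$. We abbreviate asymptotically almost surely to a.a.s.
Throughout, $n$ and $N$ exceed a sufficiently large absolute constant.

\subsection{Graph Theory}

Let $n$ be a power of $4$, let $m=\sqrt n$, and let $\Sigma=\{0,1\}^{\log m}$.
We mostly consider $k$-partite graphs with \emph{blocks}
$V_i=\{i\}\times\Sigma\times\Sigma$ for $i\in[k]$. In $\calG(n,p,k)$, each pair
of vertices from distinct blocks is an edge independently with probability $p$.
A \emph{non-edge} is a non-adjacent pair from distinct blocks. The usual
Erd\H{o}s--R\'enyi distribution on $N$ vertices is $\calG(N,p)$.

An \emph{input} is a pair $(x,y)\in\Sigma^k\times\Sigma^k$, and it
\emph{selects} the vertices $(i,x_i,y_i)$. It is a \emph{clique on}
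$S\subseteq[k]$ if the vertices that it selects in the blocks of $S$ are
pairwise adjacent. The search problem $\NE_G$ asks for a non-edge among the
selected vertices. It is total exactly when $G$ has no $k$-clique. We write
\[
 \tau=\frac{\log n}{\log(1/p)}.
\]

\subsection{Proof Complexity}

A \emph{semantic cutting planes refutation} of a CNF formula is a sequence of
linear inequalities ending in $0\ge1$. Each inequality expresses a clause of the
formula, or is implied over $\{0,1\}$ by at most two earlier inequalities. The
\emph{length} is the number of inequalities. This system includes the usual
syntactic rules, and it is closed under fixing variables.

A \emph{triangle} is a set of inputs of the form $\{(x,y): a(x)\le b(y)\}$ with
$a,b\colon\Sigma^k\to\R$. A \emph{triangle-DAG} for $\NE_G$~\cite{GGKS} is a
rooted DAG of out-degree at most $2$ whose nodes are labeled by triangles, such
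that:
\begin{enumerate}[nosep]
\item the triangle at the root contains all inputs;
\item the triangle at an inner node is covered by the triangles at its children;
\item for each leaf with a nonempty triangle, some non-edge is selected by all
inputs in that triangle.
\end{enumerate}

\subsection{Binary Encoding of Clique Formula}

For a graph $G$ on $\{0,1\}^{\log N}$, the variables of $\BC(G,k)$ are the bits
of $k$ vertices $z_1,\dots,z_k$. For all $i\ne j$ and all $u,v$ that are equal
or non-adjacent, there is a clause forbidding $(z_i,z_j)=(u,v)$.

For a $k$-partite graph $G$, the variables of $\BCb(G,k)$ are the bits of an
input $(x,y)$. For each non-edge there is a clause forbidding that both of its
vertices are selected.

\begin{proposition}[\cite{Sok17,HP}]\label{prop:dag}
A semantic cutting planes refutation of $\BCb(G,k)$ of length $L$ yields a
triangle-DAG for $\NE_G$ with at most $L$ nodes.
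\end{proposition}

To obtain the DAG, label each inequality by the set of inputs violating it. This
set is a triangle, since each variable depends only on $x$ or only on $y$.

\subsection{Communication Complexity}

Alice holds $x$ and Bob holds $y$. A \emph{GT-protocol}, or deterministic
protocol with a \GT{} oracle, is a binary decision tree whose inner nodes ask
whether $a(x)\le b(y)$, for arbitrary real-valued functions $a$ and $b$. Its
\emph{cost} is its depth. Sending one bit is a special case of such a query. We
record the elementary bounds.

\begin{proposition}\label{prop:easy}
Let $t=\lceil2\tau\rceil+2$.
\begin{enumerate}[label=(\alph*),nosep]
\item For every $G$, a triangle-DAG for $\NE_G$ has at least $n^2$ nodes, and a
GT-protocol for $\NE_G$ has cost at least $2\log n$.
\item A.a.s., if $\bm G\sim\calG(n,p,k)$ has no $k$-clique, then
$\BCb(\bm G,k)$ has a resolution refutation of length $O(n^t)$, and
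$\NE_{\bm G}$ has a protocol of cost $t\log n$.
\end{enumerate}
Part (b) also holds for $\BC(\bm G,k)$ with $\bm G\sim\calG(N,p)$, with $N$ in
place of $n$.
\end{proposition}

\begin{proof}
A fixed non-edge is selected by an $n^{-2}$ fraction of the inputs, which gives
(a). For (b), if $k\ge t$, the expected number of choices of the first $t$
members that form a clique is at most $n^tp^{t(t-1)/2}\le1/n$. So it suffices to
query, or to exchange, all bits of the first $\min(k,t)$ members.
\end{proof}

\section{Correlation Properties of Random Graphs}\label{sec:graphs}

This section isolates the one property of random graphs that we use. From now on
$2\le k\le n^{1/200}$ and $0<p<1$, and we set
\[
 \lambda=m^{1/40}=n^{1/80}.
\]
An integer $q$ is \emph{admissible} if $1\le q\le k$ and
$2p^{-16q}\le\sqrt\lambda$. For admissible $q$ we write $Q=16q$, and we have
\begin{equation}\label{eq:params}
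 32k\le\sqrt\lambda,\qquad Q\le\sqrt\lambda,\qquad 2p^{-Q}\le\sqrt\lambda.
\end{equation}

A \emph{context} for $U\subseteq[k]$ is a set $K$ of vertices from distinct
blocks outside $U$, with $|K|+|U|\le Q$. For $x,y\in\Sigma^U$, consider the
$e=|K||U|+\binom{|U|}2\le Q|U|$ pairs that lie inside
$K\cup\{(i,x_i,y_i):i\in U\}$ but not inside $K$. Let $W^K_U(x,y)=p^{-e}$ if all
these pairs are edges, and let $W^K_U(x,y)=0$ otherwise. Define
\[
 \Delta_U^K=\sum_{U'\subseteq U}(-1)^{|U\setminus U'|}\,W^K_{U'}.
\]
Here and below, a function indexed by a set of blocks ignores all other
coordinates. We have $W^K_\emptyset=\Delta^K_\emptyset=1$. By M\"obius inversion
and \eqref{eq:params},
\begin{equation}\label{eq:delta}
 W^K_J=\sum_{U\subseteq J}\Delta^K_U
 \qquad\text{and}\qquad
 |\Delta^K_U|\le(2p^{-Q})^{|U|}\le\lambda^{|U|/2}.
\end{equation}
Let $\dist(y,y')$ be the number of blocks in which $y$ and $y'$ differ.

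\begin{definition}\label{def:decor}
A graph is \emph{$q$-decorrelated} if for all $U\subseteq[k]$, all contexts
$K,K'$ for $U$, and all $y,y'\in\Sigma^U$,
\[
 \Bigl|\E_{\bm x\sim\Sigma^U}
 \bigl[\Delta^K_U(\bm x,y)\,\Delta^{K'}_U(\bm x,y')\bigr]\Bigr|
 \le\lambda^{|U|}\,m^{-\dist(y,y')/3},
\]
and the same holds with the roles of $x$ and $y$ exchanged.
\end{definition}

It will be important that $K$ and $K'$ may be unrelated.

\begin{lemma}\label{lem:random}
If $q$ is admissible, then $\bm G\sim\calG(n,p,k)$ is a.a.s.\
$q$-decorrelated.
\end{lemma}

\begin{proof}
Fix $U,K,K',y,y'$, and let $\bm\Gamma$ be the expectation in
Definition~\ref{def:decor}, viewed as a function of $\bm G$. Let
$D=\{i\in U:y_i\ne y'_i\}$. If $D$ is empty, then \eqref{eq:delta} gives the
bound, so assume otherwise. For $\ell=2\lceil m^{1/4}\rceil$,
\[
 \E_{\bm G}[\bm\Gamma^\ell]=
 \E_{\bm x^1,\dots,\bm x^\ell\sim\Sigma^U}\ \E_{\bm G}\
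 \prod_{s=1}^\ell\Delta^K_U(\bm x^s,y)\,\Delta^{K'}_U(\bm x^s,y').
\]

Fix $x^1,\dots,x^\ell$. Suppose that for some $i\in D$ and some $s$, the value
$x^s_i$ occurs only once among $x^1_i,\dots,x^\ell_i$. Since $y_i\ne y_i'$ and
the contexts avoid block $i$, the vertex $z=(i,x^s_i,y_i)$ is involved in only
one factor, namely $\Delta^K_U(x^s,y)$. Averaging over the edges at $z$ turns
$W^K_{U'\cup\{i\}}(x^s,y)$ into $W^K_{U'}(x^s,y)$ for each
$U'\subseteq U\setminus\{i\}$. These two terms have opposite signs in
$\Delta^K_U$, so the inner expectation is zero.

Otherwise, for every $i\in D$, at least $\ell/2$ of the values
$x^1_i,\dots,x^\ell_i$ repeat an earlier value. For one block this has
probability at most $2^\ell(\ell/m)^{\ell/2}$, and the blocks are independent.
With \eqref{eq:delta} we get
$\E[\bm\Gamma^\ell]\le\lambda^{|U|\ell}(4\ell/m)^{|D|\ell/2}$. Since $\ell$ is
even, Markov's inequality gives
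\[
 \Pr\bigl[|\bm\Gamma|>\lambda^{|U|}m^{-|D|/3}\bigr]
 \le(4\ell m^{-1/3})^{|D|\ell/2}\le2^{-m^{1/4}}.
\]
Counting both roles of $x$ and $y$, there are at most
$2(kn+1)^{4Q}=2^{O(m^{1/80}\log m)}$ conditions. A union bound completes the
proof.
\end{proof}

\section{Lower Bound for Cutting Planes}\label{sec:cp}

We prove the lower bound for the block encoding, in the following form.

\begin{theorem}\label{thm:cp}
Let $2\le k\le n^{1/200}$ and $0<p<1$. For $\bm G\sim\calG(n,p,k)$, a.a.s.\
every triangle-DAG for $\NE_{\bm G}$ has at least $n^{\tau/10^6}$ nodes. Hence
every semantic cutting planes refutation of $\BCb(\bm G,k)$ has length at least
$n^{\tau/10^6}$.
\end{theorem}

Let us first derive Theorem~\ref{thm:main}, by the standard restriction to
blocks (cf.~\cite{BIS,REGJR}). Let $n$ be the largest power of $4$ with
$n\le N/k$. Then $n>N/(4k)$, so $k\le n^{1/200}$ and $\log n\ge\frac12\log N$.
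Fix the leading $\log(N/n)$ bits of $z_i$ to the binary expansion of $i-1$. This
turns $\BC(\bm G,k)$ into the block formula of a graph distributed as
$\calG(n,p,k)$, and Theorem~\ref{thm:cp} gives the lower bound. The upper bound
is Proposition~\ref{prop:easy}(b), since $\log N/\log(1/p)\ge1$.

Corollary~\ref{cor:ramsey} follows in turn. The Ramsey principle has one
additional variable, which chooses between a clique and an independent set, and
fixing it to choose a clique leaves $\BC(\bm G,c\log N)$. The formula is a.a.s.\
unsatisfiable and has $O(\log^2N)$ variables, which gives the upper bound.

Theorem~\ref{thm:cp} also applies to the encoding with variables $r_{i,a}$ and
$s_{i,b}$ for $a,b\in\Sigma$, clauses $\bigvee_ar_{i,a}$ and $\bigvee_bs_{i,b}$,
and one clause of width $4$ per non-edge (compare the interpolated encodings
of~\cite{REGR}). Indeed, setting $r_{i,a}=\one[x_i=a]$ and
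$s_{i,b}=\one[y_i=b]$ turns a refutation into a triangle-DAG for $\NE_G$.

We obtain Theorem~\ref{thm:cp} from a deterministic statement.

\begin{theorem}\label{thm:dag}
Let $q$ be admissible and let $G$ be $q$-decorrelated. Then every triangle-DAG
for $\NE_G$ has more than $\frac12\lambda^{q/2}$ nodes. Moreover, if $q=k$, then
$G$ has a $k$-clique.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:cp}]
If $\tau<3000$, Proposition~\ref{prop:easy}(a) suffices. Otherwise let
\begin{equation}\label{eq:q}
 q=\min\bigl(k,\lfloor\tau/3000\rfloor\bigr).
\end{equation}
This is admissible, as $2p^{-16q}\le2n^{16/3000}\le n^{1/160}$. By
Lemma~\ref{lem:random}, $\bm G$ is a.a.s.\ $q$-decorrelated. If $q=k$, then
$\bm G$ has a $k$-clique, so no triangle-DAG exists. If $q<k$, then
$q\ge\tau/6000$, and the number of nodes exceeds
$\frac12n^{q/160}\ge n^{q/161}\ge n^{\tau/10^6}$. The statement on refutations
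follows from Proposition~\ref{prop:dag}.
\end{proof}

In what follows, $q$ is admissible and $G$ is $q$-decorrelated.

\subsection{Technical Lemmas and Definitions}

A nonempty set $A\subseteq\Sigma^k$ is \emph{$\rho$-spread outside $S$} if
\[
 \Pr_{\bm x\sim A}[\bm x_I=\alpha]\le(\rho/m)^{|I|}
 \qquad\text{for all }I\subseteq[k]\setminus S\text{ and }\alpha\in\Sigma^I.
\]
In that case, any subset containing at least half of $A$ is $2\rho$-spread
outside $S$. We say that $A$ is \emph{constant on $F$} if $x_F$ is the same for
all $x\in A$. Its \emph{density} is then $d_F(A)=|A|/m^{k-|F|}\le1$. The
following way of restoring spreadness is standard~\cite{GLMWZ,GPW}.

\begin{lemma}\label{lem:restore}
Let $A$ be nonempty and constant on $F$, and let $F\subseteq S$. There are
$I\subseteq[k]\setminus S$ and $A'\subseteq A$ such that $A'$ is constant on
$S\cup I$, is $\lambda$-spread outside $S\cup I$, and satisfies
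$d_{S\cup I}(A')\ge\lambda^{|I|}d_F(A)$.
\end{lemma}

\begin{proof}
Keeping the most frequent value of $x_S$ gives $A_1\subseteq A$ with
$d_S(A_1)\ge d_F(A)$. Among all sets $A'=\{x\in A_1:x_I=\alpha\}$ with
$I\subseteq[k]\setminus S$, choose one that maximizes
$\lambda^{-|I|}d_{S\cup I}(A')$. Comparing with $I=\emptyset$ gives the density
bound. If $A'$ were not $\lambda$-spread outside $S\cup I$, fixing a violating
assignment would increase the maximized quantity.
\end{proof}

\begin{definition}
A set $A\subseteq\Sigma^k$ is \emph{$S$-structured} if it is constant on $S$, is
$2\lambda$-spread outside $S$, and has $d_S(A)\ge\lambda^{-q}$. A rectangle
$A\times B$ is \emph{live} if, for some $S$ with $|S|\le2q$, both $A$ and $B$
are $S$-structured and the inputs in $A\times B$ are cliques on $S$.
\end{definition}

If $X$ and $Y$ each contain at least half of $\Sigma^k$, then $X\times Y$ is
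live with $S=\emptyset$. The graph enters the proof only through the next lemma,
which is proved in Section~\ref{sec:gt}.

\begin{lemma}\label{lem:protocol}
Let $\Pi$ be a GT-protocol of cost at most $q\log\lambda$, defined on a live
rectangle, whose outputs are sets of at most $2q$ blocks. Then some input
$(x,y)$ in the rectangle is a clique on $\Pi(x,y)$.
\end{lemma}

We will apply it to a protocol that comes from the following game.

\begin{definition}[Closure game]\label{def:game}
Let $X\subseteq\Sigma^k$, $a\colon X\to\R$ and $x\in X$. A set $S\subseteq[k]$
is \emph{closed for $x$} if there is an $S$-structured set
\[
 A\subseteq\{x'\in X:\ x'_S=x_S\text{ and }a(x')\le a(x)\}.
\]
The game on $x$ starts with $S=\emptyset$ and lasts $q+1$ rounds. In each round,
first \emph{Challenger} and then \emph{Defender} adds a possibly empty set of
new blocks to $S$. Each player may add at most $q$ blocks over the whole game.
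Defender wins if $S$ is closed for $x$ at the end of every round. We call $x$
\emph{good for $(X,a)$} if Defender has a winning strategy, and \emph{bad}
otherwise.
\end{definition}

\begin{lemma}\label{lem:game}
For every $X$ and $a$, at most $\lambda^{-q/2}m^k$ elements are bad for $(X,a)$.
\end{lemma}

\subsection{Proof of Theorem~\ref{thm:dag}}

We first prove the theorem from Lemmas~\ref{lem:protocol} and~\ref{lem:game},
and then return to the closure game.

\begin{proof}[Proof of Theorem~\ref{thm:dag}]
If $q=k$, apply Lemma~\ref{lem:protocol} to the protocol on
$\Sigma^k\times\Sigma^k$ that immediately outputs $[k]$. This gives a
$k$-clique.

Now suppose that a triangle-DAG for $\NE_G$ has $L\le\frac12\lambda^{q/2}$
nodes. Number them so that children precede parents and the root is $L$. Let
$T_t=\{(x,y):a_t(x)\le b_t(y)\}$ be the triangle at node $t$. Put
$X_1=Y_1=\Sigma^k$ and
\[
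 X_{t+1}=\{x\in X_t: x\text{ is good for }(X_t,a_t)\},\qquad
 Y_{t+1}=\{y\in Y_t: y\text{ is good for }(Y_t,-b_t)\}.
\]
By Lemma~\ref{lem:game}, each of $X_L$ and $Y_L$ contains at least half of
$\Sigma^k$. So $X_L\times Y_L$ is a live rectangle inside $T_L$.

Let $t$ be the smallest node such that $T_t\cap(X_t\times Y_t)$ contains a live
rectangle $A\times B$, and let $S_0$ be its set of fixed blocks. If $t$ is a
leaf, then all inputs in $A\times B$ select the same non-edge, say in blocks $i$
and $j$. Thus $A$ is constant on $\{i,j\}$. Since $2\lambda<m$, spreadness
forces $i,j\in S_0$, which is impossible because the inputs are cliques on
$S_0$. So $t$ is an inner node.

Consider the following protocol on $A\times B$. With one query, the players find
a child $s$ of $t$ with $(x,y)\in T_s$. Since $s<t$, we have $x\in X_{s+1}$ and
$y\in Y_{s+1}$. So Alice has a winning strategy for Defender in the game on $x$
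for $(X_s,a_s)$, and Bob has one in the game on $y$ for $(Y_s,-b_s)$. We fix
these strategies in advance, and the players run them against each other.

More precisely, let $J_0=\emptyset$, and for $r=1,\dots,q+1$ do the following.
Alice treats $J_{r-1}$ as Challenger's move in round $r$ and announces her reply
$I_r$. Bob then treats $I_r$ as Challenger's move in round $r$ and announces his
reply $J_r$. A Defender adds at most $q$ blocks in total, so by induction all of
these Challenger moves are legal. Since $\sum_r|J_r|\le q$, some $J_r$ with
$1\le r\le q+1$ is empty. For the first such $r$, the protocol outputs
\[
 S=I_1\cup J_1\cup\dots\cup I_{r-1}\cup J_{r-1}\cup I_r.
\]
This is the current set at the end of round $r$ in both games. Hence $S$ is
closed for both $x$ and $y$, and $|S|\le2q$.

Each announced block takes at most $\log k+2$ bits, including a flag bit, and
each move takes one more bit to terminate. By \eqref{eq:params}, the cost is at
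most
\[
 1+2q(\log k+2)+(2q+2)\le q(2\log k+9)\le q\log\lambda.
\]
By Lemma~\ref{lem:protocol}, some $(x,y)\in A\times B$ is a clique on its output
$S$. Let $s$ be the child chosen on this input, and let $A'\subseteq X_s$ and
$B'\subseteq Y_s$ witness that $S$ is closed for $x$ and for $y$. Every
$(x',y')\in A'\times B'$ agrees with $(x,y)$ on $S$ and satisfies
\[
 a_s(x')\le a_s(x)\le b_s(y)\le b_s(y').
\]
Thus $A'\times B'$ is a live rectangle inside $T_s\cap(X_s\times Y_s)$,
contradicting the minimality of $t$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:game}]
Suppose that the set $E_0$ of bad elements has $d_\emptyset(E_0)>\lambda^{-q/2}$.
The game is finite and has perfect information, so for each $x\in E_0$ we may
fix a winning strategy $\sigma_x$ for Challenger. We construct a single play in
which Defender beats one of these strategies.

Let $S_r$ be the current set after $r$ rounds, and let $c_r$ and $f_r$ be the
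numbers of blocks added so far by Challenger and by Defender. We maintain a set
$E_r\subseteq E_0$, constant on $S_r$, with two properties. First, for every
$x\in E_r$, the play so far is legal, follows $\sigma_x$, and has ended each
round with a set closed for $x$. Second,
\begin{equation}\label{eq:game}
 d_{S_r}(E_r)\ge\lambda^{-q/2}\,4^{-r}\,(2k)^{-c_r}\,\lambda^{f_r}.
\end{equation}
Both hold for $r=0$. Whenever $r\le q+1$ and $c_r\le q$, we have
$4^r(2k)^{c_r}\le(32k)^q\le\lambda^{q/2}$, so the right-hand side of
\eqref{eq:game} is at least $\lambda^{f_r-q}$.

Consider round $r+1\le q+1$. Each $\sigma_x$ with $x\in E_r$ prescribes a legal
move for Challenger. Since
$\sum_{J\subseteq[k]}(2k)^{-|J|}=(1+\frac1{2k})^k<2$, some move $J$ is
prescribed for at least a $\frac12(2k)^{-|J|}$ fraction of $E_r$. Challenger
plays $J$, and we keep only these elements. Apply Lemma~\ref{lem:restore} to
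them with $F=S_r$ and $S=S_r\cup J$. We get a set $I$ of blocks, which Defender
plays, and a subset $E'$. This subset is constant on $S_{r+1}=S_r\cup J\cup I$,
is $\lambda$-spread outside $S_{r+1}$, and satisfies
\[
 d_{S_{r+1}}(E')\ge\tfrac12(2k)^{-|J|}\lambda^{|I|}\,d_{S_r}(E_r).
\]

Let $\theta$ be a median of $a$ on $E'$, and put
\[
 A=\{x\in E':a(x)\le\theta\},\qquad E_{r+1}=\{x\in E':a(x)\ge\theta\}.
\]
Each of these sets contains at least half of $E'$. So both satisfy the density
bound \eqref{eq:game} for $r+1$, and both have density at least
$\lambda^{f_{r+1}-q}$. As densities are at most $1$, we get $f_{r+1}\le q$, and
Defender's move is legal. Moreover, $A$ is $2\lambda$-spread outside $S_{r+1}$
and has density at least $\lambda^{-q}$, so it is $S_{r+1}$-structured. Hence
$A$ witnesses that $S_{r+1}$ is closed for every $x\in E_{r+1}$.

By \eqref{eq:game}, the set $E_{q+1}$ is nonempty. For any $x$ in it, Defender
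has won against $\sigma_x$, a contradiction.
\end{proof}

\section{Lower Bound for Communication with a Greater Than Oracle}\label{sec:gt}

The formal version of Theorem~\ref{thm:gt-informal} is the following.

\begin{theorem}\label{thm:gt}
Let $2\le k\le n^{1/200}$ and $0<p<1$. For $\bm G\sim\calG(n,p,k)$, a.a.s.\
every GT-protocol for $\NE_{\bm G}$ has cost at least $\tau\log n/10^6$.
\end{theorem}

Theorem~\ref{thm:gt-informal} follows by restricting to blocks as in
Section~\ref{sec:cp}, with the remaining bits of each member split evenly
between the players. The upper bound is Proposition~\ref{prop:easy}(b).

\begin{proof}[Proof of Theorem~\ref{thm:gt}]
If $\tau<3000$, use Proposition~\ref{prop:easy}(a). Otherwise choose $q$ as in
\eqref{eq:q}, so that $\bm G$ is a.a.s.\ $q$-decorrelated. If $q=k$, then
$\bm G$ has a $k$-clique and no protocol exists. If $q<k$, take a protocol for
$\NE_{\bm G}$ and replace each output by its two blocks. No input is a clique on
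its output, so by Lemma~\ref{lem:protocol} the cost exceeds
$q\log\lambda\ge\tau\log n/480000$.
\end{proof}

It remains to prove Lemma~\ref{lem:protocol}. We continue to assume that $q$ is
admissible and that $G$ is $q$-decorrelated.

\subsection{Extending Cliques}

Our adversary lets one player reveal the chosen blocks one step later than the
other. It therefore works with the following asymmetric objects.

\begin{definition}
A \emph{configuration} $(S,A,B)$ consists of $S\subseteq[k]$ with $|S|\le Q$ and
nonempty sets $A,B\subseteq\Sigma^k$ such that:
\begin{enumerate}[nosep]
\item $A$ is constant on $S$ and $2\lambda$-spread outside $S$;
\item $B$ is $m^{2/3}$-spread outside $S$;
\item every $(x,y)\in A\times B$ is a clique on $S$.
\end{enumerate}
An element $y\in B$ is \emph{safe} if, for every $J\subseteq[k]\setminus S$ with
$|S|+|J|\le Q$, the set
\[
 A_{y,J}=\{x\in A:(x,y)\text{ is a clique on }S\cup J\}
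\]
has size at least $\frac12\lambda^{-|J|/2}|A|$ and is $\sqrt m$-spread outside
$S\cup J$.
\end{definition}

Here $A$ is Alice's side. Since Definition~\ref{def:decor} is symmetric,
everything below also applies when $A$ is Bob's side. Note that $B$ need not be
constant on $S$.

\begin{lemma}\label{lem:safe}
In every configuration $(S,A,B)$, at least half of the elements of $B$ are safe.
\end{lemma}

\begin{proof}
For $y\in B$, let $K(y)=\{(i,x_i,y_i):i\in S\}$, which is the same for all
$x\in A$. Below, $U$ ranges over the nonempty subsets of $[k]\setminus S$ with
$|S|+|U|\le Q$. For $I\subseteq[k]\setminus S$ and $\alpha\in\Sigma^I$, put
\[
 c_{U,I,\alpha}(y)=\E_{\bm x\sim A}
 \bigl[\one[\bm x_I=\alpha]\,\Delta^{K(y)}_U(\bm x,y)\bigr].
\]
When $I=\emptyset$ we write $c_U(y)$.

\begin{claim}\label{claim:coef}
We have
$\E_{\bm y\sim B}|c_{U,I,\alpha}(\bm y)|\le(2\lambda m^{-1/6})^{|U|}$.
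\end{claim}

\begin{proof}
Let $u=|U|$, and let $\varepsilon(y)$ be the sign of $c_{U,I,\alpha}(y)$. For
$\xi\in\Sigma^U$ define
\[
 \nu(\xi)=\Pr_{\bm x\sim A}[\bm x_I=\alpha\text{ and }\bm x_U=\xi],\qquad
 h(\xi)=\E_{\bm y\sim B}
 \bigl[\varepsilon(\bm y)\,\Delta_U^{K(\bm y)}(\xi,\bm y)\bigr].
\]
The quantity to be bounded is $\sum_\xi\nu(\xi)h(\xi)$. Since
$\sum_\xi\nu(\xi)\le1$ and $\nu(\xi)\le(2\lambda/m)^u$, we have
$\sum_\xi\nu(\xi)^2\le(2\lambda/m)^u$.

Let $\bm y,\bm y'\sim B$ be independent. Expanding the square and applying
Definition~\ref{def:decor} with the contexts $K(\bm y)$ and $K(\bm y')$ gives
\[
 \sum_\xi h(\xi)^2\le(m\lambda)^u\,\E\bigl[m^{-\dist(\bm y_U,\bm y'_U)/3}\bigr].
\]
By the spreadness of $B$, we have $\Pr[\bm y_D=\bm y'_D]\le m^{-|D|/3}$ for all
$D\subseteq U$. Therefore
\[
 \E\bigl[m^{-\dist(\bm y_U,\bm y'_U)/3}\bigr]
 \le\sum_{D\subseteq U}m^{-(u-|D|)/3}\Pr[\bm y_D=\bm y'_D]\le(2m^{-1/3})^u.
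\]
By Cauchy--Schwarz, $\sum_\xi\nu(\xi)h(\xi)\le(4\lambda^2m^{-1/3})^{u/2}$, as
claimed.
\end{proof}

We collect these coefficients in the sum
\[
 Z(y)=\sum_U\ \sum_{I:\,16|I|\le|U|}\ \sum_{\alpha\in\Sigma^I}
 m^{|I|}\,|c_{U,I,\alpha}(y)|.
\]
There are at most $k^u$ sets $U$ of size $u$. For each of them, the weights
$m^{|I|}$ add up to at most $\sum_{t\le u/16}(km^2)^t\le2(km^2)^{u/16}$. Using
Claim~\ref{claim:coef}, $k\le m^{1/80}/32$ and $\lambda=m^{1/40}$, we obtain
\[
 \E_{\bm y\sim B}[Z(\bm y)]
 \le2\sum_{u\ge1}\Bigl(\tfrac1{16}\,
 m^{\frac1{80}+\frac1{1280}+\frac18+\frac1{40}-\frac16}\Bigr)^u
 \le2\sum_{u\ge1}16^{-u}<\frac14,
\]
because the exponent of $m$ is $\frac{209}{1280}-\frac16<0$. So at least half of
the $y\in B$ have $Z(y)\le1/2$. We show that each such $y$ is safe.

Fix $J$, and let $W(x)=W^{K(y)}_J(x,y)$. As $K(y)$ is a clique, on $A$ the
function $W$ equals $p^{-e}$ times the indicator of $A_{y,J}$, where
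$e\le Q|J|$. By \eqref{eq:delta},
\[
 \E_{\bm x\sim A}[W(\bm x)]=1+\sum_{\emptyset\ne U\subseteq J}c_U(y)
 \ge1-Z(y)\ge\tfrac12.
\]
Hence $|A_{y,J}|\ge\frac12p^{Q|J|}|A|\ge\frac12\lambda^{-|J|/2}|A|$.

Now let $I\subseteq[k]\setminus(S\cup J)$ have size $t\ge1$, and let
$\alpha\in\Sigma^I$. Expand
$\E_{\bm x\sim A}[\one[\bm x_I=\alpha]\,W(\bm x)]$ by \eqref{eq:delta}. The
subsets of $J$ of size at least $16t$ contribute at most
$m^{-t}Z(y)\le\frac12m^{-t}$. A subset of size $u<16t$, possibly empty,
contributes at most $\lambda^{u/2}(2\lambda/m)^t$, and there are at most
$Q^u\le\lambda^{u/2}$ subsets of size $u$. So the small subsets contribute at
most $\lambda^{16t}(2\lambda/m)^t$ in total. It follows that
\[
 \Pr_{\bm x\sim A_{y,J}}[\bm x_I=\alpha]
 =\frac{\E_{\bm x\sim A}[\one[\bm x_I=\alpha]\,W(\bm x)]}
       {\E_{\bm x\sim A}[W(\bm x)]}
 \le2\Bigl(\frac{2\lambda^{17}}m\Bigr)^t+\frac1{m^t}
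 \le\Bigl(\frac{5\lambda^{17}}m\Bigr)^t.
\]
Since $5\lambda^{17}=5m^{17/40}\le\sqrt m$, the element $y$ is safe.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:protocol}}

Let $S_0$ be the set of fixed blocks of the given live rectangle. We walk down
$\Pi$ from the root. After $r$ queries we maintain a configuration $(S,A,B)$, in
which $A$ may be either player's side, and a set $F\subseteq S$, such that:
\begin{enumerate}[label=(\roman*),nosep]
\item all inputs of the configuration lie in the given rectangle and reach the
current node of $\Pi$;
\item $S_0\subseteq S$, $|S|\le14q$, and $B$ is constant on $F$;
\item $d_S(A)\,d_F(B)\ge\lambda^{-2q}\,16^{-r}\,\lambda^{|S\setminus S_0|/2}$.
\end{enumerate}
The live rectangle satisfies these conditions for $r=0$, with $F=S=S_0$. Suppose
that the current node is not a leaf, so that $r+1\le q\log\lambda$ and
$16^{r+1}\le\lambda^{4q}$. We write the next step for the case that $A$ is
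Alice's side.

\paragraph{Restoring Bob's side.}
Apply Lemma~\ref{lem:restore} to the set of safe elements of $B$. By
Lemma~\ref{lem:safe}, we obtain $J\subseteq[k]\setminus S$ and a set $B'$ of
safe elements that is constant on $S\cup J$, is $\lambda$-spread outside
$S\cup J$, and satisfies
\[
 d_{S\cup J}(B')\ge\tfrac12\lambda^{|J|}d_F(B).
\]
Densities are at most $1$, so (iii) gives
\[
 1\ge d_S(A)\,d_{S\cup J}(B')\ge\lambda^{-6q+(|S\setminus S_0|+|J|)/2}.
\]
Thus $|S\setminus S_0|+|J|\le12q$, and $|S\cup J|\le14q\le Q$.

\paragraph{Extending the clique.}
Let $A'=A_{y,J}$ for $y\in B'$. This set does not depend on the choice of $y$,
since $B'$ is constant on $S\cup J$. All inputs in $A'\times B'$ are cliques on
$S\cup J$. As $y$ is safe, $A'$ is $\sqrt m$-spread outside $S\cup J$, and
\[
 d_S(A')\ge\tfrac12\lambda^{-|J|/2}d_S(A).
\]

\paragraph{Answering the query.}
Suppose that the current node asks whether $a(x)\le b(y)$. We use the usual
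median argument for real comparisons (see, e.g.,~\cite{BEGJ}). Let $\theta$ be a
median of $a$ on $A'$. If at least half of $B'$ has $b(y)\ge\theta$, keep these
$y$ and the $x$ with $a(x)\le\theta$. Otherwise, keep the $y$ with $b(y)<\theta$
and the $x$ with $a(x)\ge\theta$. In both cases we get a rectangle
$A''\times B''$ on which the answer is constant, and which retains at least half
of $A'$ and at least half of $B'$.

The set $B''$ is constant on $S\cup J$ and $2\lambda$-spread outside it. The set
$A''$ is constant on $S$ and $2\sqrt m$-spread outside $S\cup J$, and
$2\sqrt m\le m^{2/3}$. Hence $(S\cup J,B'',A'')$ is a configuration with the
players' roles exchanged, and we take $S$ as the new $F$. Conditions (i) and
(ii) hold by construction, and (iii) holds because
\[
 d_{S\cup J}(B'')\,d_S(A'')\ge\tfrac1{16}\,\lambda^{|J|/2}\,d_S(A)\,d_F(B).
\]

\paragraph{At a leaf.}
Eventually we reach a leaf, with a configuration $(S,A,B)$ and an output $S^*$
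of at most $2q$ blocks. Put $J=S^*\setminus S$, so that $|S|+|J|\le16q=Q$. By
Lemma~\ref{lem:safe} there is a safe $y\in B$, and $A_{y,J}$ is then nonempty.
Any element of $A_{y,J}$, together with $y$, forms an input that reaches this
leaf and is a clique on $S\cup J\supseteq S^*$. This proves
Lemma~\ref{lem:protocol}, and with it Theorems~\ref{thm:cp}
and~\ref{thm:gt}.\qed

\end{document}
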